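\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Art}{Art}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

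\title{Strong approximation for square values of cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brauer--Manin obstruction accounts for every failure of strong approximation on the square root stack of a smooth plane cubic over a number field. No place has to be omitted. The obstruction is transcendental, and it is present exactly when the Jacobian has a rational point of order $2$. For smooth cubic hypersurfaces of higher dimension strong approximation always holds. We deduce the local-global principle for primitive solutions of every equation $ax^3+by^3+cz^3=dw^2$, and weak approximation for the points at which a nonsingular cubic form in at least three variables is squareful.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\Z[x_0,\dots,x_n]$ be a cubic form and $d$ a non-zero integer. The equation
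\begin{equation}\label{eq:main}
F(x_0,\dots,x_n)=dw^2
\end{equation}
has many integer solutions, because any vector can be rescaled to give one. It becomes a serious problem once the solution is required to be \emph{primitive}, i.e.\ $\gcd(x_0,\dots,x_n)=1$. One then asks whether primitive solutions over all $\Z_p$ guarantee a primitive solution over $\Z$, and which local solutions can be approximated by global ones.

These are questions about integral points on a stack. Let $k$ be a number field, $D\subset\PP^n_k$ the hypersurface $F=0$ and $X:=\PP^n_k[\sqrt{D}]$ the root stack of order $2$ along $D$. A point outside $D$ is integral on $X$ at a finite place if it meets $D$ there with even multiplicity. Points which are integral everywhere are also called \emph{Darmon points}, after \cite{Darmon}. If $D$ is smooth then $X$ is a smooth proper Fano orbifold, and it is geometrically simply connected for $n\geq 2$. The analogue for $X$ of Colliot-Th\'el\`ene's conjecture on rationally connected varieties is that the Brauer--Manin obstruction should control its integral points.

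Such questions are well understood in dimension one. Darmon and Granville \cite{DG} raised the local-global problem for generalized Fermat equations, and Beukers \cite{Beukers} parametrised the solutions in the spherical case. Bhargava and Poonen \cite{BP} and Christensen \cite{Christensen} treated stacky curves of genus less than $\frac12$. Santens \cite{Santens} proved that descent along the universal cover controls strong approximation on every tame stacky curve of genus less than $1$, which covers binary cubic forms.

In higher dimension there are results for orbifolds attached to quadrics, due to Mitankin, Nakahara and Streeter \cite{MNS}, and for split toric varieties, due to Moerman \cite{Moerman}. Nakahara and Streeter \cite{NS} studied the parallel problem for Campana points. A smooth plane cubic lies outside the scope of these results. The pair $(\PP^2,D)$ has only finitely many automorphisms, the curve $D$ need not have a rational point, and there are too few variables for the circle method. As far as we know, the local-global principle for \eqref{eq:main} was open even for diagonal ternary forms.

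Our main result settles the problem for all smooth cubics with $n\geq2$. The adelic space $X(\A_k)$ and its Brauer--Manin set are described in \S\ref{sec:prelim} and \S\ref{sec:brauer}.

\begin{theorem}\label{thm:main}
Let $k$ be a number field, $D\subset\PP^n_k$ a smooth cubic hypersurface and $X=\PP^n_k[\sqrt D]$.
\begin{enumerate}
\item Suppose that $n=2$ and let $J$ be the Jacobian of $D$. The closure of the set of rational points in $X(\A_k)$ is $X(\A_k)^{\Br}$. This is all of $X(\A_k)$ if and only if $J(k)[2]=0$.
\item If $n\geq 3$ then $X$ satisfies strong approximation, i.e.\ the rational points are dense in $X(\A_k)$.
\end{enumerate}
\end{theorem}

The classes responsible for the obstruction in (1) survive over $\overline{k}$. Example \ref{ex:obstruction} shows their effect on the equation $x^3+y^3+2z^3=w^2$. They rarely obstruct the existence of solutions of \eqref{eq:main}.

\begin{theorem}\label{thm:hasse}
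Let $F\in\Z[x_0,\dots,x_n]$ be a nonsingular cubic form with $n\geq 2$, and let $d\neq0$ be an integer. If $n=2$, assume that $F$ has a non-trivial zero over $\Q_2$ or that the Jacobian of $F=0$ has no rational point of order $2$.

If \eqref{eq:main} has a primitive solution over $\Z_p$ for every prime $p$, then it has a primitive solution over $\Z$ with $w\neq0$.
\end{theorem}

The local condition at $p$ is automatic when $F$ has a non-trivial $p$-adic zero. For instance, Selmer's form $3x^3+4y^3+5z^3$ has no non-trivial rational zero, but it takes a value in every class of $\Q^\times/\Q^{\times2}$ at primitive vectors. Diagonal forms always satisfy the hypothesis of Theorem \ref{thm:hasse}, which gives the following.

\begin{corollary}\label{cor:fermat}
Let $a,b,c,d$ be non-zero integers. The generalized Fermat equation
\[
ax^3+by^3+cz^3=dw^2
\]
has an integer solution with $\gcd(x,y,z)=1$ if and only if it has a primitive solution over every $\Z_p$.
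\end{corollary}

The obstruction disappears completely if square values are replaced by squareful ones.

\begin{corollary}\label{cor:campana}
Let $D\subset\PP^n_k$ be a smooth cubic hypersurface with $n\geq2$. The Campana points of $(\PP^n,\frac12D)$ satisfy weak approximation.
\end{corollary}

The proof of Theorem \ref{thm:main} moves along two lines. A general line in $X$ is a stacky curve with three points of order $2$, and the twists of its universal cover are conics. Passing to these twists and approximating on them is the method of \cite{DG,Beukers,Santens}. A single line does not suffice, since it is not simply connected. On the first line we therefore allow the point to be non-integral at one prime $\p$, whose Frobenius we prescribe. As in Hasse's treatment of quaternary quadratic forms, the reciprocity law makes the relevant conic soluble at $\p$. The Brauer--Manin condition then says exactly that the reduction of our point modulo $\p$ is the residual point of a tangent line to the cubic. A second line, $\p$-adically close to this tangent, lets us restore integrality at $\p$ without losing it anywhere else.

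\begin{remark}
The method needs the general line to have a universal cover of genus $0$, so it does not apply to root stacks of higher order along a cubic. We also do not know whether the hypothesis for $n=2$ in Theorem \ref{thm:hasse} can be dropped.
\end{remark}

\subsection*{Structure}
In \S\ref{sec:prelim} we describe the adelic points of $X$ and state the standard results that we use. In \S\ref{sec:lines} we carry out the descent on a line and construct points which are integral away from one prime. The relevant Brauer classes are computed in \S\ref{sec:brauer}. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and the applications and the example are in \S\ref{sec:applications}.

\subsection*{Conventions}
Throughout, $k$ is a number field, $F\in k[x_0,\dots,x_n]$ is a cubic form defining a smooth hypersurface $D$, and $U:=\PP^n_k\setminus D$. A finite place $v$ is identified with its normalised valuation. Its ring of integers is $\OO_v\subset k_v$ and its residue field is $\F_v$. Reduction modulo $v$ is denoted by a bar. Cohomology is \'etale cohomology.

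\section{Preliminaries}\label{sec:prelim}

\subsection{Adelic points}
For a finite place $v$ and $x=(x_0:\dots:x_n)\in U(k_v)$ put
\[
i_v(x):=v(F(x_0,\dots,x_n))-3\min_j v(x_j).
\]
This is a locally constant function on $U(k_v)$. If $F$ has coefficients in $\OO_v$ then it is the intersection multiplicity of $x$ with the divisor $F=0$.

\begin{definition}
A point $x\in U(k_v)$ is \emph{integral} at $v$ if $i_v(x)$ is even. We write $X(\A_k)$ for the restricted product of the spaces $U(k_v)$, over all places of $k$, with respect to the subsets of integral points.
\end{definition}

Rescaling $F$ or changing coordinates alters only finitely many of the functions $i_v$, so it does not change $X(\A_k)$. The set $U(k)$ embeds diagonally. An adelic point $(x_v)$ lies in its closure if and only if the following holds for every sufficiently large finite set of places $S$: there are points $x\in U(k)$ which are arbitrarily close to $x_v$ for $v\in S$ and integral outside $S$.

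\begin{remark}
The space just defined is the dense subset of Christensen's adelic space \cite{Christensen} on which no component lies over $D$. Working with it means that no theory of stacks is needed below.
\end{remark}

\subsection{Residues}
We use two facts about Brauer groups, for which see \cite[\S3.7]{CTS}. Let $Y$ be a regular integral noetherian scheme on which $2$ is invertible, let $Z\subset Y$ be a regular divisor and let $\alpha\in\Br(Y\setminus Z)[2]$. Then $\alpha$ has a residue $\partial\alpha\in H^1(Z,\Z/2\Z)$.

First, let $g:Y'\to Y$ be a morphism from a regular integral scheme whose image is not contained in $Z$. Suppose that a prime divisor $Z'$ occurs in $g^*Z$ with multiplicity $m>0$. Then at the generic point of $Z'$ we have
\begin{equation}\label{eq:residue}
\partial_{Z'}(g^*\alpha)=m\cdot g^*(\partial\alpha).
\end{equation}
Second, a Brauer class on a dense open subset of a smooth variety in characteristic $0$ extends to the whole variety if all its residues vanish.

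\subsection{Hilbert irreducibility}
We need Hilbert's theorem in combination with weak approximation; see \cite{Ekedahl} and \cite[Ch.~3]{Serre}.

\begin{lemma}\label{lem:hilbert}
Let $V$ be a smooth $k$-rational variety and $W\to V$ a finite \'etale morphism with $W$ geometrically connected. Let $M/k$ be a finite extension and $S$ a finite set of places. The points $t\in V(k)$ for which $W_t\times_kM$ is connected are dense in $\prod_{v\in S}V(k_v)$.
\end{lemma}

\section{Descent on lines}\label{sec:lines}

\subsection{The conics covering a line}
Let $K$ be a field containing $k$. A line $\Lambda\subset\PP^n_K$ is \emph{transversal} if $\Lambda\cap D$ is the spectrum of a cubic \'etale $K$-algebra $L$.

\begin{definition}
Let $\Lambda$ be transversal and let $x,x'\in(\Lambda\cap U)(K)$. Choose linear forms $\lambda,\lambda'$ on $\Lambda$ with zeros $x,x'$. We say that $x$ and $x'$ are \emph{linked} on $\Lambda$ if the restriction of $\lambda'/\lambda$ to $\Lambda\cap D$ lies in $K^\times L^{\times2}$.
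\end{definition}

\begin{construction}\label{con:conic}
Parametrise $\Lambda$ by $(s:t)\mapsto sa+tb$, where $a,b\in K^{n+1}$ and $c:=F(a)\neq0$. Let $g(T):=F(Ta+b)/c$ and let $\theta$ be the class of $T$ in $L=K[T]/(g)$. Then
\[
F(sa+tb)=c\,N_{L/K}(s-\theta t).
\]
Two points $(s:t)$ and $(s':t')$ outside $D$ are linked if and only if $s-\theta t$ and $s'-\theta t'$ agree in $L^\times/K^\times L^{\times2}$.

For $\delta\in L^\times$ let $q_\delta(\xi)$ be the coefficient of $\theta^2$ in $\delta\xi^2$, with respect to the basis $1,\theta,\theta^2$. Euler's formula gives
\[
q_\delta(\xi)=\Tr_{L/K}\bigl(\delta\xi^2/g'(\theta)\bigr),
\]
so $q_\delta$ is a nondegenerate quadratic form on $L$. Let $C_\delta$ be the conic $q_\delta=0$. On $C_\delta$ we can write $\delta\xi^2=s-\theta t$. Here $(s,t)\neq(0,0)$ because $L$ is geometrically reduced, so we obtain a morphism
\[
\varphi_\delta:C_\delta\to\Lambda:\ \xi\mapsto(s:t).
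\]
It satisfies
\begin{equation}\label{eq:square}
F(sa+tb)=c\,N_{L/K}(\delta)\,N_{L/K}(\xi)^2.
\end{equation}
A point $(s:t)\in(\Lambda\cap U)(K)$ lifts to $C_\delta(K)$ if and only if $s-\theta t\in\delta K^\times L^{\times2}$.
\end{construction}

\begin{lemma}\label{lem:linked}
If $x$ and $x'$ are linked then $\alpha(x)=\alpha(x')$ for every $\alpha\in\Br(U_K)[2]$.
\end{lemma}

\begin{proof}
Both points lift to the same conic $C_\delta$, which is therefore isomorphic to $\PP^1_K$. By \eqref{eq:square} every multiplicity of $\varphi_\delta^*D$ is even. By \eqref{eq:residue} the class $\varphi_\delta^*\alpha$ then lies in $\Br\PP^1_K=\Br K$.
\end{proof}

Now take $K=k$. Fix a finite set $S_\Lambda$ of places which contains the archimedean places and those above $2$, and outside which the following hold: the vectors $a,b$ are integral with linearly independent reductions, $c$ is a unit, and $g$ has integral coefficients and unit discriminant.

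\begin{lemma}\label{lem:good}
Let $v\notin S_\Lambda$ and suppose that $\delta\in L^\times$ has even valuation at every place of $L$ above $v$. Then $C_\delta(k_v)\neq\emptyset$, and every point of $\varphi_\delta(C_\delta(k_v))$ outside $D$ is integral.
\end{lemma}

\begin{proof}
The maximal order of $L\otimes k_v$ is the \'etale $\OO_v$-algebra $\OO_v[\theta]$. Multiplying $\delta$ by a square does not change $C_\delta$ as a cover of $\Lambda$, so over $k_v$ we may assume that $\delta\in\OO_v[\theta]^\times$. Then $q_\delta$ is a unimodular ternary form, and hence isotropic.

Represent a point of $C_\delta(k_v)$ by some $\xi\in\OO_v[\theta]$ with $\bar\xi\neq0$. The algebra $\OO_v[\theta]\otimes\F_v$ is reduced, so $\delta\xi^2=s-\theta t$ has non-zero reduction. Thus $sa+tb$ is a primitive vector. By \eqref{eq:square} the value of $F$ at it has valuation $2v(N_{L/k}(\xi))$.
\end{proof}

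\subsection{Points which are integral away from one prime}

\begin{proposition}\label{prop:oneprime}
Let $\Lambda$ be a transversal line over $k$. Let $M/k$ be a finite Galois extension such that $L\otimes_kM$ is a field, and let $\sigma\in\Gal(M/k)$. Let $S$ be a finite set of places which contains $S_\Lambda$ and the places ramified in $M$, and whose decomposition groups generate the abelianisation of $\Gal(M/k)$. Let $x_v\in(\Lambda\cap U)(k_v)$ for $v\in S$.

Then there is a place $\p\notin S$, with Frobenius in $\Gal(M/k)$ conjugate to $\sigma$, with the following property. There exist points $x\in(\Lambda\cap U)(k)$ which are arbitrarily close to $x_v$ for $v\in S$ and integral outside $S\cup\{\p\}$.
\end{proposition}

\begin{proof}
Let $I_L$ be the id\`ele group of the cubic field $L$. Let $N/L$ be the maximal abelian extension of exponent $2$ which is unramified away from the places above $S$. It is a finite extension, and the Artin map induces an isomorphism
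\begin{equation}\label{eq:artin}
I_L\Big/\Bigl(L^\times\cdot I_L^2\cdot\prod_{w\nmid S}\OO_w^\times\Bigr)\cong\Gal(N/L).
\end{equation}
Write $x_v=(s_v:t_v)$. Let $y\in I_L$ be the id\`ele with component $s_v-\theta t_v\in(L\otimes k_v)^\times$ for $v\in S$ and component $1$ elsewhere. Let $\gamma\in\Gal(N/L)$ be its Artin symbol.

We first make $\gamma$ compatible with $\sigma$. Since $\Gal(LM/L)=\Gal(M/k)$, we have $N\cap LM=LM_0$ for a subextension $M_0/k$ of $M$ whose Galois group is killed by $2$. The restriction of $\gamma$ to $M_0$ is $\Art_{M_0/k}(N_{L/k}(y))$. If we rescale the pairs $(s_v,t_v)$ by $\mu=(\mu_v)\in\prod_{v\in S}k_v^\times$, then the points $x_v$ do not change and this restriction is multiplied by
\[
\Art_{M_0/k}(\mu)^3=\Art_{M_0/k}(\mu).
\]
By the assumption on $S$, every element of $\Gal(M_0/k)$ has this form. We may thus assume that $\gamma$ and $\sigma$ agree on $M_0$. They are then the restrictions of a single element of $\Gal(NM/L)$.

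By Chebotarev's theorem, this element is a Frobenius at some prime $\mathfrak P$ of $L$ which has degree $1$ over $k$ and does not lie above $S$. Let $\p$ be the place of $k$ below $\mathfrak P$. Its Frobenius in $\Gal(M/k)$ is conjugate to $\sigma$. Let $\pi\in I_L$ be a uniformiser at $\mathfrak P$. The Artin symbol of $y\pi$ is $\gamma^2=1$, so \eqref{eq:artin} allows us to write
\[
y\pi=\delta z^2u,\qquad \delta\in L^\times,\quad z\in I_L,\quad u\in\prod_{w\nmid S}\OO_w^\times.
\]

For $v\in S$ we have $\delta z_v^2=s_v-\theta t_v$. Hence $z_v$ is a point of $C_\delta(k_v)$ above $x_v$. For $v\notin S\cup\{\p\}$ the element $\delta$ has even valuation at all places above $v$, so Lemma \ref{lem:good} applies. The conic $C_\delta$ therefore has a point over every completion other than $k_\p$. By Hilbert reciprocity it has one over $k_\p$ too, and so $C_\delta\cong\PP^1_k$.

Choose $\xi\in C_\delta(k)$ close to $z_v$ for all $v\in S$. By Lemma \ref{lem:good} the point $x:=\varphi_\delta(\xi)$ is as required.
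\end{proof}

\subsection{Restoring integrality}
The next lemma reduces the removal of the exceptional prime to a local question.

\begin{lemma}\label{lem:move}
Let $x\in U(k)$ and let $\p$ be a finite place. Suppose that there is a non-empty $\p$-adically open set of transversal $k_\p$-lines through $x$, each of which contains an integral point linked to $x$. Let $S$ be a finite set of places with $\p\notin S$.

Then there exist points $x'\in U(k)$, arbitrarily close to $x$ at the places of $S$, which are integral at $\p$ and at every place at which $x$ is integral.
\end{lemma}

\begin{proof}
Choose a line $\Lambda$ in the given open set which is defined over $k$. In the notation of Construction \ref{con:conic}, write $x=(s:t)$ and put $\delta:=s-\theta t$. The conic $C_\delta$ has the rational point $\xi=1$, which lies above $x$. By assumption it also has a $k_\p$-point $\xi_\p$ whose image is integral.

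Let $S'$ be a finite set containing $S\cup S_\Lambda$ outside which $\delta$ is a unit. Choose $\xi\in C_\delta(k)$ close to $\xi_\p$ at $\p$ and close to $1$ at the places of $S'\setminus\{\p\}$. Put $x':=\varphi_\delta(\xi)$. Since the $i_v$ are locally constant, $x'$ is integral at $\p$ and $i_v(x')=i_v(x)$ for all finite $v\in S'\setminus\{\p\}$. At the remaining finite places $x'$ is integral by Lemma \ref{lem:good}.
\end{proof}

\section{Brauer classes attached to a plane cubic}\label{sec:brauer}

In this section $n=2$. We write $E$ for the curve $D$, $J$ for its Jacobian and $H$ for the class of a line section. Let
\[
\tau:E\to E
\]
send a point $Q$ to the residual intersection of $E$ with the tangent at $Q$, so that $\tau(Q)\sim H-2Q$. This map is a torsor under $J[2]$, acting by translation. Its fixed points are the flexes.

If $Q_1+Q_2+Q_3\sim H$ then $\tau(Q_1)+\tau(Q_2)+\tau(Q_3)\sim 3H-2H=H$. Pushing forward divisors therefore defines an endomorphism $\Lambda\mapsto\tau_*\Lambda$ of the dual plane.

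Let $B$ be the group of Galois invariant homomorphisms $\chi:J[2]\to\Z/2\Z$. The Weil pairing identifies $B$ with $J(k)[2]$. Each $\chi\in B$ gives a class $\chi_*[\tau]\in H^1(E,\Z/2\Z)$. Its image in $H^1(E_{\overline k},\Z/2\Z)=\Hom(J[2],\Z/2\Z)$ is $\chi$.

\begin{proposition}\label{prop:brauer}
For every $\chi\in B$ there is a class $\alpha_\chi\in\Br(U)[2]$ with the following properties.
\begin{enumerate}
\item Its residue along $E$ is $\chi_*[\tau]$.
\item For every field $K\supset k$ and every $K$-line $\Lambda$, it vanishes at all points of $U(K)$ on the line $\tau_*\Lambda$.
\end{enumerate}
The map $\chi\mapsto\alpha_\chi$ induces an isomorphism $B\cong\Br(U)[2]/\Br(k)[2]$.
\end{proposition}

\begin{proof}
The Kummer sequence gives a surjection $H^2(U,\mu_2)\to\Br(U)[2]$. Consider the Gysin sequence
\[
H^2(U,\mu_2)\xrightarrow{\partial}H^1(E,\Z/2\Z)\xrightarrow{\iota_*}H^3(\PP^2_k,\mu_2).
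\]
By the projective bundle formula \cite[Ch.~VI]{Milne}, the last group is $H^3(k,\mu_2)\oplus H^1(k,\Z/2\Z)\cdot h$, where $h$ is the class of a line. In particular it injects into $H^3(\Lambda_0,\mu_2)$ for any $k$-line $\Lambda_0$.

Take $\Lambda_0=\tau_*\Lambda$ for a general $k$-line $\Lambda$. Then $\Lambda_0$ is transversal and $\tau$ maps $\Lambda\cap E$ isomorphically onto $\Lambda_0\cap E$. The torsor $\tau$ is therefore trivial over $\Lambda_0\cap E$. The Gysin map commutes with restriction to a transversal line, so $\iota_*(\chi_*[\tau])=0$. This yields a class $\alpha_\chi$ satisfying (1).

Next let $I$ be the variety of pairs $(x,\Lambda)$ with $x\in\tau_*\Lambda$. It is the projectivisation of a vector bundle on the dual plane, so $\Br I=\Br k$. The reduced preimage of $E$ in $I$ is the image of the integral variety
\[
\{(Q,\Lambda):Q\in\Lambda\cap E\}
\]
under $(Q,\Lambda)\mapsto(\tau(Q),\Lambda)$. This map is birational onto its image, because $\tau$ is injective on a general line section. So $\tau$ becomes trivial at the generic point of that preimage. By \eqref{eq:residue} the pullback of $\alpha_\chi$ is unramified on $I$, and hence lies in $\Br(k)[2]$. Subtracting this constant gives (2).

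Finally, consider the map
\[
\Br(U)[2]\to H^1(E_{\overline k},\Z/2\Z)^{\Gal(\overline k/k)}=B
\]
given by the residue. It sends $\alpha_\chi$ to $\chi$. If $\alpha$ is in its kernel then $\partial\alpha$ comes from a class $e\in H^1(k,\Z/2\Z)$, and $0=\iota_*(e)=3e\cdot h$. Thus $e=0$ and $\alpha\in\Br\PP^2_k=\Br k$.
\end{proof}

Fix a finite set of places $S_F$ containing the archimedean places and those above $6$. We take it large enough for the following to hold over the ring of $S_F$-integers. The form $F$ has integral coefficients and defines a smooth curve $\EE$, the map $\tau$ extends to a $J[2]$-torsor $\EE\to\EE$, and every $\alpha_\chi$ extends to the complement of $\EE$.

For $v\notin S_F$ and $P\in\EE(\F_v)$, write
\[
[\tau](P)\in H^1(\F_v,J[2])=J[2]/(\mathrm{Frob}_v-1)J[2]
\]
for the class of the fibre over $P$. Let $x\in U(k_v)$. If $i_v(x)=0$ then $\alpha_\chi(x)\in\Br\OO_v=0$. If $i_v(x)>0$ then \eqref{eq:residue} gives
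\begin{equation}\label{eq:evaluation}
\inv_v\alpha_\chi(x)=\tfrac12\, i_v(x)\,\chi\bigl([\tau](\bar x)\bigr)\in\tfrac12\Z/\Z.
\end{equation}
In particular $\alpha_\chi$ vanishes on integral points at all $v\notin S_F$, so the following definition makes sense.

\begin{definition}
The \emph{Brauer--Manin set} $X(\A_k)^{\Br}$ consists of the $(x_v)\in X(\A_k)$ with $\sum_v\inv_v\alpha(x_v)=0$ for all $\alpha\in\Br(U)[2]$.
\end{definition}

By Proposition \ref{prop:brauer} it suffices to test the classes $\alpha_\chi$. Hence $X(\A_k)^{\Br}$ is open and closed. It contains $U(k)$ by the reciprocity law.

\begin{lemma}\label{lem:surjective}
Let $v\notin S_F$ split completely in $k(J[2])$, and let $\psi:B\to\frac12\Z/\Z$ be a homomorphism. There is a point $x\in U(k_v)$ with $i_v(x)=3$ and $\inv_v\alpha_\chi(x)=\psi(\chi)$ for all $\chi\in B$.
\end{lemma}

\begin{proof}
By Lang's theorem there is a point $Q\in\EE(\F_v)$. If we take $Q$ and $\tau(Q)$ as origins of the source and target, then $\tau$ becomes multiplication by $-2$. By Lang's theorem again, the Kummer map $P\mapsto[\tau](P)$ surjects onto $H^1(\F_v,J[2])=J[2]$. This group in turn surjects onto the dual of $B$. Choose $P$ which induces $\psi$. As $P$ is a smooth point of the reduction, it has a lift $x$ with $i_v(x)=3$. Now apply \eqref{eq:evaluation}.
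\end{proof}

\section{Strong approximation}\label{sec:proof}

\subsection{Nearly tangent lines}
We keep the notation of \S\ref{sec:brauer}. The following lemma supplies the local input for Lemma \ref{lem:move}.

\begin{lemma}\label{lem:tangent}
Let $v\notin S_F$ and let $x\in U(k_v)$ with $i_v(x)>0$. Suppose that $\bar x=\tau(\bar Q)$ for a point $\bar Q\in\EE(\F_v)$ different from $\bar x$. Then there is a non-empty open set of transversal $k_v$-lines through $x$, each of which contains an integral point linked to $x$.
\end{lemma}

\begin{proof}
We represent points by primitive vectors. The polar conic $\sum_jx_j\,\partial F/\partial x_j$ of $x$ meets $E$ in the points whose tangent passes through $x$. On the special fibre it cuts out the divisor $2\bar x+\tau^*(\bar x)$. Since $\tau$ is \'etale and $\bar Q\neq\bar x$, the point $\bar Q$ occurs in this divisor with multiplicity $1$. By Hensel's lemma it lifts to a point $Q\in\EE(\OO_v)$ whose tangent passes through $x$.

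Put $R:=\tau(Q)$. Then $\bar R=\bar x\neq\bar Q$ and
\[
F(sR+tQ)=c\,s^2t.
\]
Here $c$ is a unit, since the special fibre of $\EE$ contains no line. After rescaling we have $x=R+\varepsilon Q$ with $v(\varepsilon)=i_v(x)>0$. The vector $\varepsilon R+Q$ is primitive and $F$ takes the value $c\varepsilon^2$ at it. It therefore defines an integral point.

We now perturb the tangent. For a vector $Q'$ close to $Q$ put
\[
R':=x-\varepsilon Q',\qquad x':=\varepsilon R'+Q',
\]
and let $\Lambda$ be the line through $x$ and $Q'$, parametrised by $sR'+tQ'$. The lines obtained in this way fill a neighbourhood of the tangent in the pencil through $x$. All but finitely many of them are transversal, and we consider only those. The point $x'$ is close to $\varepsilon R+Q$, so it is integral.

The form $F(sR'+tQ')$ is close to $cs^2t$. Over $\overline{k_v}$ it therefore has one root at which $t/s$ is small and two roots at which $s/t$ is small. This gives a decomposition $L=k_v\times L'$ with $L'$ quadratic. We have $x=(1:\varepsilon)$ and $x'=(\varepsilon:1)$, so the ratio of linear forms in the definition of linkage is
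\[
\rho=\frac{s-\varepsilon t}{t-\varepsilon s}.
\]
As $Q'$ tends to $Q$, the value of $-\varepsilon\rho$ tends to $1$ at the first root and to $\varepsilon^2$ at the other two. For $Q'$ close enough, the element $-\varepsilon\rho\in L^\times$ is thus the product of $(1,\varepsilon^2)$ and an element which is a principal unit in every factor of $L$. Principal units are squares, since $v\nmid2$. Hence $\rho\in k_v^\times L^{\times2}$, and $x'$ is linked to $x$.
\end{proof}

\subsection{Plane cubics}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We have seen that the closure of $U(k)$ lies in $X(\A_k)^{\Br}$. Conversely, let $(x_v)\in X(\A_k)^{\Br}$, and let $S\supset S_F$ be a finite set outside which $x_v$ is integral. Then
\begin{equation}\label{eq:sum}
\sum_{v\in S}\inv_v\alpha_\chi(x_v)=0\qquad\text{for all }\chi\in B,
\end{equation}
and this persists under small changes of the $x_v$. We must approximate $(x_v)_{v\in S}$ by a rational point which is integral outside $S$.

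Let $M:=k(J[2])$, so that $\Gal(M/k)\subset\operatorname{GL}_2(\F_2)\cong S_3$. If this group has order divisible by $3$, let $\sigma$ be an element of order $3$. Otherwise the group is cyclic, and we let $\sigma$ be a generator. In both cases the homomorphisms $J[2]\to\Z/2\Z$ fixed by any given conjugate of $\sigma$ are exactly the elements of $B$.

The variety of pairs $(Q,\Lambda)$ with $Q\in\Lambda\cap E$ is a $\PP^1$-bundle over $E$, so it is geometrically integral. Apply Lemma \ref{lem:hilbert} to it over the variety of transversal lines which contain no flex. We obtain such a line $\Lambda$ over $k$ which passes arbitrarily close to $x_v$ for all $v\in S$, and for which $L\otimes_kM$ is a field. After moving the $x_v$ slightly we may assume that they lie on $\Lambda$ for $v\in S$.

Choose a finite set $S'\supset S$ which satisfies the hypotheses of Proposition \ref{prop:oneprime}, and outside which the reduction of $\Lambda$ contains no fixed point of $\tau$. For $v\in S'\setminus S$ the reduction of $\Lambda$ has more than three rational points, and at most three of them lie on $\EE$. For these $v$ we may therefore replace $x_v$ by a point of $\Lambda(k_v)$ with $i_v(x_v)=0$.

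Proposition \ref{prop:oneprime}, applied with $S'$, now gives a place $\p\notin S'$ with Frobenius conjugate to $\sigma$. It also gives a point $x\in(\Lambda\cap U)(k)$ which is close to $x_v$ for $v\in S$ and integral outside $S\cup\{\p\}$. If $i_\p(x)$ is even then we are done, so assume that it is odd.

The invariants of $\alpha_\chi(x)$ vanish outside $S\cup\{\p\}$. Hence \eqref{eq:sum} and the reciprocity law give $\inv_\p\alpha_\chi(x)=0$. By \eqref{eq:evaluation}, the element
\[
[\tau](\bar x)\in J[2]/(\mathrm{Frob}_\p-1)J[2]
\]
is killed by every $\chi\in B$. By the choice of $\sigma$ these are all the characters of this quotient. So $[\tau](\bar x)=0$, which means that $\bar x=\tau(\bar Q)$ for some $\bar Q\in\EE(\F_\p)$. We have $\bar Q\neq\bar x$, because $\bar x$ lies on the reduction of $\Lambda$ and is therefore not fixed by $\tau$. Lemmas \ref{lem:tangent} and \ref{lem:move} now produce a point $x'\in U(k)$ which is close to $x$ at the places of $S$ and integral outside $S$. This proves the first assertion.

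If $B=0$ then $X(\A_k)^{\Br}=X(\A_k)$ by Proposition \ref{prop:brauer}. If $B\neq0$, start with a rational point and use Lemma \ref{lem:surjective} to change its invariants at a single place. The resulting adelic point is not in the Brauer--Manin set.
\end{proof}

\subsection{Cubic hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Choose a linear subspace $\PP^3\subset\PP^n$ over $k$ which meets $D$ in a smooth cubic surface $\Sigma$, and a Lefschetz pencil of plane sections of $\Sigma$ defined over $k$. Let $a\in U(k)$ be a point on the axis of this pencil. Let $V$ be the variety of planes $\Pi\subset\PP^n$ through $a$ for which $\Pi\cap D$ is smooth. It is a dense open subset of a Grassmannian. The points of order $2$ on the Jacobians of the curves $\Pi\cap D$ form a finite \'etale cover $W\to V$ of degree $3$.

We claim that $W$ is geometrically connected. It suffices to check this over the pencil, and we may work over $\mathbb C$. Since $H_1(\Sigma(\mathbb C),\Z)=0$, the vanishing cycles generate the first homology of a smooth member \cite{Lamotke}. Two of them are therefore linearly independent modulo $2$. The corresponding Picard--Lefschetz transvections generate $\operatorname{GL}_2(\F_2)$, which is transitive on the three non-zero vectors. This proves the claim.

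Let $(x_v)\in X(\A_k)$. Let $S$ be a finite set, containing the archimedean places, outside which $a$ and the $x_v$ are integral. By Lemma \ref{lem:hilbert} there is a plane $\Pi\in V(k)$ which passes arbitrarily close to $x_v$ for $v\in S$, and such that the Jacobian of $\Pi\cap D$ has no rational point of order $2$.

Choose $y_v\in(\Pi\cap U)(k_v)$ close to $x_v$ for $v\in S$, and put $y_v:=a$ for $v\notin S$. For almost all $v$, the function $i_v$ computed in coordinates on $\Pi$ is the restriction of the function $i_v$ on $\PP^n$. So $(y_v)$ is an adelic point of $\Pi[\sqrt{\Pi\cap D}]$, and the condition of being integral in $\PP^n$ outside $S$ defines an open neighbourhood of it. By part (1) this neighbourhood contains rational points arbitrarily close to $y_v$ for $v\in S$.
\end{proof}

\section{Primitive solutions and Campana points}\label{sec:applications}

To apply Theorem \ref{thm:main} to \eqref{eq:main}, we need local solutions at which the classes $\alpha_\chi$ vanish.

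\begin{lemma}\label{lem:zero}
Let $n=2$ and let $v$ be any finite place.
\begin{enumerate}
\item If $E(k_v)\neq\emptyset$ then for every sufficiently large integer $m$ there is a point $x\in U(k_v)$ with $i_v(x)=m$ at which all the $\alpha_\chi$ vanish.
\item If $E(k_v)=\emptyset$ and $v\nmid2$ then all the $\alpha_\chi$ vanish on $U(k_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $Q\in E(k_v)$. Choose a $k_v$-line $\Lambda$ through $Q$ which is not tangent at $Q$ and contains no other point of $Q+J[2]$. Then $\tau_*\Lambda$ meets $E$ with multiplicity $1$ at $\tau(Q)$. So $i_v$ takes every sufficiently large value on the $k_v$-points of this line near $\tau(Q)$. Now apply Proposition \ref{prop:brauer}(2).

For (2), note that every $k_v$-line is transversal and that its algebra $L$ is a cubic field. The map $k_v^\times/k_v^{\times2}\to L^\times/L^{\times2}$ is injective because the degree is odd. Both groups have order $4$ because $v\nmid 2$, so $L^\times=k_v^\times L^{\times2}$. Any two points of $\PP^2(k_v)$ are therefore linked. By Lemma \ref{lem:linked} each $\alpha_\chi$ is constant on $U(k_v)$, and by Proposition \ref{prop:brauer}(2) the constant is $0$.
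\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hasse}]
For a prime $p$ let $\Omega_p\subset U(\Q_p)$ be the set on which $i_p(x)-v_p(d)$ is even and non-negative, and let $\Omega_\infty:=U(\mathbb R)$. For $p\nmid d$ the set $\Omega_p$ consists of the integral points, so $\Omega:=\prod_v\Omega_v$ is open in $X(\A_\Q)$.

Each $\Omega_p$ is non-empty. If $D(\Q_p)\neq\emptyset$, this holds because $i_p$ takes all large values near a smooth point of $D$. Otherwise the given primitive solution has $w\neq0$ and defines a point of $\Omega_p$.

If $n\geq3$, or if $n=2$ and $J(\Q)[2]=0$, then Theorem \ref{thm:main} gives a rational point in $\Omega$. In the remaining case $E(\Q_2)\neq\emptyset$. By Lemma \ref{lem:zero}, every $\Omega_p$ then contains a point at which all the $\alpha_\chi$ vanish. So does $\Omega_\infty$, by Proposition \ref{prop:brauer}(2). Thus $\Omega$ meets $X(\A_\Q)^{\Br}$, and again it contains a rational point.

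Represent this point by a primitive vector $x\in\Z^{n+1}$. Then $F(x)=\pm dw^2$ for a non-zero integer $w$. Since $F$ has odd degree, either $x$ or $-x$ solves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fermat}]
The Jacobian of $ax^3+by^3+cz^3=0$ is the curve $Y^2=T^3-432(abc)^2$. Suppose that it has a rational point of order $2$. Then $2(abc)^2$ is a cube, so
\[
v_2(a)+v_2(b)+v_2(c)\equiv1\pmod 3.
\]
Three distinct residues modulo $3$ have sum $0$, so two of these valuations are congruent modulo $3$. Every unit of $\Z_2$ is a cube, so the ratio of the corresponding two coefficients is a cube in $\Q_2$. The form therefore has a non-trivial $2$-adic zero. Hence Theorem \ref{thm:hasse} applies in all cases.
\end{proof}

We turn to Campana points. Fix a finite set $S_0$ of places, containing the archimedean ones, outside which $F$ has integral coefficients. Put $\Omega_v:=U(k_v)$ for $v\in S_0$, and $\Omega_v:=\{x\in U(k_v):i_v(x)\neq1\}$ otherwise. The \emph{Campana points} of $(\PP^n,\frac12D)$ outside $D$ are the points of $U(k)$ which lie in every $\Omega_v$. Weak approximation means that they are dense in $\prod_v\Omega_v$ for the product topology. Allowing points on $D$, as in \cite{NS}, makes no difference, since $D(k_v)$ lies in the closure of $\Omega_v$.

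\begin{proof}[Proof of Corollary \ref{cor:campana}]
Let $(x_v)\in\prod_v\Omega_v$ and let $S\supset S_0$ be a sufficiently large finite set. For $v\notin S$ replace $x_v$ by a point with $i_v(x_v)=0$. This gives a point of $X(\A_k)$. If $n=2$, use Lemma \ref{lem:surjective} to replace one component outside $S$ by a point with $i_v=3$, in such a way that the result lies in $X(\A_k)^{\Br}$.

In either case Theorem \ref{thm:main} gives a rational point which is close to $x_v$ for $v\in S$, and for which $i_v$ is even or equal to $3$ at every $v\notin S$. Since the sets $\Omega_v$ are open, it is a Campana point.
\end{proof}

We end by making the obstruction explicit in one case.

\begin{example}\label{ex:obstruction}
Consider primitive integer solutions of
\[
x^3+y^3+2z^3=w^2.
\]
We claim that if $x$ and $z$ are odd and $y\equiv2\pmod4$, then $3\mid w$. Consequently, although $(-1,2,1,3)$ and $(1,0,0,1)$ are both solutions, no primitive solution is close to $(-1:2:1)$ in $\PP^2(\Q_2)$ and to $(1:0:0)$ in $\PP^2(\Q_3)$.

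Put $u:=x+y$, $r:=x-y$ and $m:=x+y+2z$. The obstruction comes from the quaternion algebra $(-3m/u,\,3F/u^3)$, which takes the value $(m,3u)$ at a solution. We check the claim directly. The integers $u$ and $m$ are odd, and the equation can be written as
\begin{equation}\label{eq:example}
4w^2=m(m^2-3mu+3u^2)+3ur^2=m^3+3u(r^2-m^2+mu).
\end{equation}
The first expression shows that $m$ and $u$ are not both negative, so $(m,3u)_\infty=1$.

Let $p\geq5$ divide $mu$. We have $(m,3u)_p=1$ in each of the three possible cases.
\begin{itemize}
\item If $p\nmid m$, then \eqref{eq:example} shows that $m$ is a square modulo $p$.
\item If $p\nmid u$, then $(m,3u)_p=(m^2-3mu+3u^2,3u)_p$ by \eqref{eq:example}, and both entries on the right are units.
\item If $p$ divides both $m$ and $u$, then $p\nmid r$ by primitivity. So $r^2-m^2+mu$ is the square of a unit, and \eqref{eq:example} gives a point on the conic defining the symbol.
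\end{itemize}

Modulo $8$ the equation reads $x+2z\equiv1$. Hence $x\equiv3\pmod 4$, so $m\equiv3u\equiv3\pmod4$ and $(m,3u)_2=-1$. The product formula forces $(m,3u)_3=-1$, so $m$ is not a square in $\Q_3$. As $m\equiv w^2\pmod3$, this gives $3\mid w$.
\end{example}

\end{document}
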